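# Necessary and sufficient conditions for the self-normalized central limit theorem under arbitrary heteroscedasticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when a self-normalized sum of independent, not necessarily identically distributed, random variables is asymptotically standard normal. We prove that a standard normal limit forces the largest summand to be negligible and the self-normalizer to be asymptotically constant. No symmetry, moment or infinitesimality condition is imposed, and the implication holds in a non-asymptotic form. This gives a Lindeberg–Feller theorem for Student's statistic, extends the theorem of Giné, Götze and Mason to arbitrary triangular arrays, and removes the negligibility hypothesis from a characterization of Shao. It follows that the wild bootstrap is valid whenever the normal approximation is. The same characterization holds for blockwise self-normalized sums of absolutely regular modulated stationary processes. The proof rests on a monotonicity formula for exponentially tilted laws.

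## 1. Introduction

When the variances of the observations change over time in an unknown way, they cannot be estimated one by one. A natural remedy is to divide a sum by the square root of its own sum of squares. Such self-normalized statistics have an extensive theory; see Bentkus, Bloznelis and Götze [1] and Jing, Shao and Wang [11] for independent data, Chen *et al.* [2] for time series, and Heinrichs and Mies [10] for recent work on change points under non-stationarity. This theory supplies sufficient conditions. Much less is known about which patterns of heteroscedasticity self-normalization can handle and which it cannot.

Zhao and Li [21] developed self-normalized inference for the modulated stationary process

$$X_i=\mu+\sigma_ie_i,\qquad i=1,\ldots,n, \tag{1.1}$$

where $\{e_i\}$ is stationary and the $\sigma_i>0$ are unknown. Their central limit theorem (CLT) assumes a strong invariance principle and a bound on the total variation of $\{\sigma_i\}$, and their wild bootstrap assumes a further third-moment condition. We ask for conditions that are also necessary. The essential difficulty is already present for independent summands. Let $X_{n1},\ldots,X_{nk_n}$ be independent for each $n$, and put $S_n=\sum_iX_{ni}$ and $V_n^2=\sum_iX_{ni}^2$. The question is whether

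$$S_n/V_n\Rightarrow N(0,1) \tag{1.2}$$

implies

$$\max_i|X_{ni}|/V_n\to0\quad\text{in probability}. \tag{1.3}$$

For ordinary sums there is no such implication, since one Gaussian summand may dominate, and Feller's converse to the CLT has to assume negligibility. For self-normalized sums there is the added possibility that a random denominator cancels the non-normality of the numerator.

First, we prove that (1.2) implies (1.3) for every array. For independent and identically distributed (i.i.d.) sequences this is part of a conjecture of Logan *et al.* [13]. It was proved by Griffin and Mason [9] under symmetry and by Giné, Götze and Mason [8] in general, and Chistyakov and Götze [3] identified all other possible limits. Without identical distributions, Egorov [6] treated symmetric summands, and Mason [15] studied infinitesimal arrays whose sums have an infinitely divisible limit. The closest result is that of Shao [17], who gave sufficient conditions for (1.2) for general independent sequences and proved them necessary *under the additional hypothesis* (1.3). To our knowledge, it has remained open whether this hypothesis can be dropped. The argument in [8] is based on even moments of $S_n/V_n$. Example 2.1 shows that in general the whole law of $|S_n/V_n|$ is not enough to decide the question.

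Second, we obtain necessary and sufficient conditions for (1.2) in terms of the distributions of the summands. In particular, (1.2) can hold only if $V_n$ is asymptotically deterministic and $S_n$ itself obeys a CLT. Thus the cancellation mentioned above never produces a standard normal limit.

Third, we consider the wild bootstrap of Wu [18] and Liu [12]. Mammen [14] related its validity to that of a normal approximation, with estimated variance, for the unnormalized sum. That hypothesis compares a fixed law with a random one, so it already requires the variance estimate to stabilize. We show that asymptotic normality of Student's statistic alone is enough.

Fourth, we transfer these results to (1.1), using separated blocks as in Chen *et al.* [2]. The errors need no moments and $\{\sigma_i\}$ needs no regularity. Under standard moment conditions, the blockwise CLT holds if and only if no block carries a fixed share of the total variance.

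Several tools in the proof are classical. The tilt $\exp(\theta S_n-\theta^2V_n^2/2)$ comes from the work on self-normalized deviations of Shao [16] and Jing, Shao and Wang [11]. Integration over the tilting parameter appears in [8, 13] and in the method of mixtures of de la Peña, Klass and Lai [4]. The use of $\cosh z\le e^{z^2/2}$ for Student's statistic goes back to Efron [5]. The new ingredient is the monotonicity formula in Proposition 2.1. Section 2 states the results, and all proofs are given in the Appendix.

## 2. Main results

Throughout, $\xi$ is a standard normal variable with distribution function $\Phi$. The letters $C$ and $c$ denote positive absolute constants that may change from line to line. A ratio with zero denominator is set equal to zero.

### 2.1. A uniform bound for the largest summand

Let $X_1,\ldots,X_n$ be independent real random variables. Define

$$S=\sum_{i=1}^nX_i,\qquad V^2=\sum_{i=1}^nX_i^2,\qquad T=\frac SV,\qquad \delta=\sup_{u\in\mathbb R}|P(T\le u)-\Phi(u)|.$$

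**Theorem 2.1.** *There is an absolute constant $C$ such that, for any independent $X_1,\ldots,X_n$, some number $v>0$ satisfies*

$$P\Big\{\max_i|X_i|>\eta v\ \text{ or }\ |V/v-1|>\eta\Big\}\le\eta,\qquad\text{where }\eta=C\{\log(1/\delta)\}^{-1/288}. \tag{2.1}$$

The bound depends neither on $n$ nor on the distributions of the $X_i$, except through $\delta$. We have not tried to optimize the exponent.

To describe the method, let $t\in\mathbb R$ and $\theta=e^t$, and write

$$Y_i=\theta X_i,\qquad A=\theta S,\qquad R=\theta V,\qquad B=R^2,\qquad U=A-\frac B2=\frac{T^2}2-\frac{(R-T)^2}2.$$

Put $K(t)=\log Ee^U$. Let $Q_t$ be the probability measure with density $e^{U-K(t)}$, and denote its moments by $E_t$, $\operatorname{Var}_t$ and $\operatorname{Cov}_t$. All of these are finite, because $z^ke^{z-z^2/2}$ is bounded for each $k$. Define

$$s(t)=E_tA,\qquad r(t)=E_tB,\qquad H(t)=\tfrac12\{3s(t)-r(t)-3K(t)\}.$$

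**Proposition 2.1.** *For any independent $X_1,\ldots,X_n$, we have $K'=s-r$, $\operatorname{Var}_tA\le r$ and*

$$H'=2\operatorname{Var}_tU+\frac12\sum_{i=1}^n(E_tY_i)^2\ge0. \tag{2.2}$$

*Moreover,*

$$K''-K'=\operatorname{Var}_t(A-B)-r\ge-2H'-3\sqrt{rH'}. \tag{2.3}$$

Let $\bar K$ be the function $K$ computed from $-X_1,\ldots,-X_n$. We shall see that $K+\bar K\le0$, with near equality only when all the $Y_i$ are small. It therefore suffices to find one large $\theta$ at which both $K$ and $\bar K$ are near zero.

A Gaussian upper tail for $T$ provides many scales at which $K$ is not far below zero, and a Gaussian lower tail does the same for $\bar K$. The difficulty is that these two sets of scales might be disjoint. At a scale that produces the event $T\approx y$, we show that $H\approx y^2$. Since every large $y$ must be produced and $H$ is monotone, $H$ can hardly increase across a gap between such scales. By (2.3), $K$ then cannot fall inside the gap.

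### 2.2. Self-normalized central limit theorem

**Theorem 2.2.** *For each $n$, let $X_{n1},\ldots,X_{nk_n}$ be independent. The following are equivalent.*

(i) *$S_n/V_n\Rightarrow N(0,1)$.*

(ii) *There are constants $v_n>0$ such that $S_n/v_n\Rightarrow N(0,1)$ and, in probability, $V_n/v_n\to1$ and $\max_i|X_{ni}|/v_n\to0$.*

(iii) *There are constants $v_n>0$ such that, with $Z_{ni}=v_n^{-1}X_{ni}\mathbf 1_{|X_{ni}|\le v_n}$,*

$$\sum_iP(|X_{ni}|>\varepsilon v_n)\to0\quad\text{for all }\varepsilon>0,$$

$$\sum_iEZ_{ni}^2\to1,\qquad\sum_iEZ_{ni}\to0,\qquad\sum_i(EZ_{ni})^2\to0.$$

In particular, (1.2) implies (1.3). The next two examples show that the hypotheses cannot be relaxed in the obvious directions.

**Example 2.1.** Let $\zeta$ be a positive random variable, $X_{n1}=-\zeta$, and $X_{ni}=1/(n-1)$ for $2\le i\le n$. Then $S_n/V_n\to1/\zeta-1$, which can have any law on $(-1,\infty)$, while one summand accounts for all of $V_n$ in the limit. The choice $\zeta=1/(1+|\xi|)$ gives $(S_n/V_n)^2\Rightarrow\chi_1^2$. Another choice makes the limit agree with $N(0,1)$ on $[0,\infty)$. So neither the absolute value nor a single tail suffices. Requiring mean zero would not help, since each summand can be given mean zero by altering it on an independent event of probability $n^{-2}$.

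**Example 2.2.** Let $\varepsilon_0,\varepsilon_1,\ldots$ be independent symmetric signs. The row $\varepsilon_1/\sqrt n,\ldots,\varepsilon_n/\sqrt n,1,-1$ gives the limit $N(0,1/3)$ and violates (1.3). Thus the unit variance in (1.2) matters. Next, list each $\varepsilon_i/\sqrt n$, $1\le i\le n$, twice in succession, and append $\varepsilon_0,-\varepsilon_0$. This row is $1$-dependent and has $V_n=2$. It satisfies (1.2) but not (1.3). This explains why the blocks in Section 2.4 are separated.

### 2.3. Wild bootstrap

Let $\bar X$ be the average of the $n$th row. For a given $\mu$, consider Student's statistic in the form

$$\hat T_n=\frac{\sum_i(X_{ni}-\mu)}{\{\sum_i(X_{ni}-\bar X)^2\}^{1/2}}.$$

Let $\{\alpha_i\}$ be i.i.d. with mean zero and variance one, independent of the data. Let $\hat T_n^*$ be the same statistic, with $\mu=0$, computed from the bootstrap data $\alpha_i(X_{ni}-\bar X)$. Write $P^*$ for probability conditional on the data.

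**Theorem 2.3.** *Suppose that the variables in each row are independent, $k_n\to\infty$ and $\hat T_n\Rightarrow N(0,1)$. Then*

$$\sup_{u\in\mathbb R}|P^*(\hat T_n^*\le u)-P(\hat T_n\le u)|\to0\quad\text{in probability}.$$

For independent data, therefore, the third-moment condition in Theorem 2.2 of Zhao and Li [21] is not needed. The wild bootstrap requires nothing beyond the CLT that it is meant to refine.

### 2.4. Blockwise self-normalization for modulated stationary processes

Consider (1.1), where the $\sigma_i$ may depend on $n$. Let $\beta(q)$ be the coefficient of absolute regularity of $\{e_i\}$. This is the total variation distance between the joint law of $\{e_i\}_{i\le0}$ and $\{e_i\}_{i\ge q}$ and the product of their laws. Let $\mathcal I_1,\ldots,\mathcal I_{\ell_n}$ be intervals of equal length in $\{1,\ldots,n\}$, and define

$$G_j=\sum_{i\in\mathcal I_j}(X_i-\mu),\qquad\Sigma^2(j)=\sum_{i\in\mathcal I_j}\sigma_i^2,\qquad T_n^{\rm bl}=\frac{\sum_jG_j}{(\sum_jG_j^2)^{1/2}}.$$

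**Assumption 2.1.** The blocks are at mutual distance at least $q_n\ge1$, with $\ell_n\to\infty$ and $\ell_n\beta(q_n)\to0$.

For independent errors one may take blocks of length one and $q_n=1$.

**Theorem 2.4.** *Let Assumption 2.1 hold.*

(i) *Theorems 2.2 and 2.3 hold for the row $G_1,\ldots,G_{\ell_n}$.*

(ii) *Suppose also that $Ee_i=0$ and that the variables $G_j^2/\Sigma^2(j)$ are uniformly integrable, with means bounded away from zero. Then $T_n^{\rm bl}\Rightarrow N(0,1)$ if and only if*

$$\max_j\Sigma^2(j)\Big/\sum_j\Sigma^2(j)\to0. \tag{2.4}$$

By part (i), the blockwise variance estimate $\sum_jG_j^2$ is automatically ratio-consistent for a deterministic sequence whenever $T_n^{\rm bl}$ is asymptotically standard normal.

The extra conditions in part (ii) hold for every $\{\sigma_i\}$ if $\{e_i\}$ is centered, has a spectral density bounded away from zero, and has summable physical dependence measures in $\mathcal L^p$ for some $p>2$. Indeed, the martingale decomposition of Wu [19] and Burkholder's inequality bound $\|G_j\|_p$ by a multiple of $\Sigma(j)$.

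**Example 2.3.** Let the $e_i$ be i.i.d., and take blocks of length one. If $Ee_i=0$, $0<Ee_i^2<\infty$ and $\sigma_i=i^\nu$, the self-normalized CLT holds if and only if $\nu\ge-1/2$. The sufficient condition in [21] covers $\nu>-1/4$.

If $\sigma_i=2^i$, no error distribution gives a standard normal limit, however skewed or heavy-tailed it is. Indeed, $\sum_i\sigma_i^2z^2\mathbf 1_{\sigma_i|z|\le\varepsilon v_n}\le4\varepsilon^2v_n^2/3$ for every real $z$, so the first two conditions in Theorem 2.2(iii) are incompatible.

### 2.5. Some possible extensions

Because the array in Theorem 2.2 is arbitrary, the theorem applies to weighted sums $\sum_iw_{ni}\sigma_ie_i$ of independent errors, with weights of either sign. These include the errors of least-squares estimates and of contrasts between period means, normalized by the corresponding weighted sum of squared errors.

Two questions are left open. We do not know the correct dependence of $\eta$ on $\delta$ in (2.1). Nor do we treat random vectors normalized by the square root of a matrix; see Giné and Götze [7] for the symmetric i.i.d. case.

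## Appendix: Proofs

**Proof of Proposition 2.1.** The $X_i$ remain independent under $Q_t$, so

$$\operatorname{Var}_tA=r-\sum_i(E_tY_i)^2.$$

The derivatives of $A$, $B$ and $U$ with respect to $t$ are $A$, $2B$ and $A-B$. Differentiation under the expectation gives

$$K'=s-r,\qquad s'=s+\operatorname{Cov}_t(A,A-B),\qquad r'=2r+\operatorname{Cov}_t(B,A-B).$$

Hence

$$2H'=r+\operatorname{Cov}_t(3A-B,A-B)=r-\operatorname{Var}_tA+4\operatorname{Var}_tU,$$

which is (2.2). The equality in (2.3) follows from $K''=s'-r'$. Since $A-B=2U-A$,

$$\operatorname{Var}_t(A-B)\ge\operatorname{Var}_tA-4(r\operatorname{Var}_tU)^{1/2}.$$

By (2.2), $\operatorname{Var}_tA\ge r-2H'$ and $\operatorname{Var}_tU\le H'/2$. This gives the inequality in (2.3). ∎

We prove Theorem 2.1 through five lemmas. Put $x=\{\log(1/\delta)\}^{1/3}$. We may assume that $x$ exceeds any given absolute constant, since otherwise (2.1) is trivial for large $C$. Call $y$ *admissible* if $\sqrt x\le y\le x^{5/4}$.

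For a function $f$ of bounded variation, $|Ef(T)-Ef(\xi)|$ is at most $\delta=e^{-x^3}$ times the total variation of $f$. Consequently, for any fixed $C_0$, any admissible $y$, any $\rho>0$ and any interval $J\subset[-C_0y,C_0y]$,

$$P(|T|>C_0y)\le2e^{-C_0^2y^2/2},\qquad E(e^{T^2/2};|T|\le C_0y)\le C_0y, \tag{A.1}$$

$$\big|E(e^{\rho T-\rho^2/2};T\in J)-P(\xi+\rho\in J)\big|\le e^{-x}. \tag{A.2}$$

For $a\in\mathbb R$ and $b>0$, let

$$L(a,b)=\log E\exp(aS-bV^2/2),\qquad g(t)=-L(0,e^{2t}).$$

The function $L$ is smooth and convex. The function $g$ increases continuously from $0$ to $-\log P(V=0)$, and $P(V=0)\le2\delta$. So for admissible $y$ we may define $t_y$ by

$$g(t_y)=10y^2.$$

Replacing every $X_i$ by $-X_i$ leaves $\delta$, $g$ and $t_y$ unchanged. Each lemma below therefore holds for both signs.

**Lemma A.1.** *For all $t$ and all $u\ge0$,*

$$g(t+u)\le e^{2u}g(t),\qquad\int_{-\infty}^tr\le Cg(t). \tag{A.3}$$

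*There is an absolute constant $C_1$ such that, for admissible $y$ and $t\le t_y$,*

$$r+|s|+|K|\le Cy^2,\qquad E(e^U;|T|>C_1y)\le1,\qquad e^K\le Cy, \tag{A.4}$$

$$(K')^2\le Cy^2\{\log(Cy)-K\}. \tag{A.5}$$

**Proof.** The first inequality in (A.3) holds because $-L(0,b)$ is concave in $b$ and vanishes at $b=0$. Fix $t$, and put

$$D=g(t)-g(t-1),\qquad\kappa=\theta L_a(0,\theta^2),\qquad F(a,b)=L(a\theta,b\theta^2)+g(t)-a\kappa.$$

Then $F$ is convex, $F(0,1)=F_a(0,1)=0$ and $F(0,e^{-2})=D$. Therefore $-2D\le F_b(0,1)\le0$. The tangent plane at $(0,1)$ gives $F\ge-2D$ for $0<b\le2$.

For every real $z$ and $u\ge0$, $E\exp(\sqrt u\,\xi z-uz^2/2)=1$. Applying Jensen's inequality to each summand separately, we get $EL(\sqrt u\,\xi,b+u)\le L(0,b)$. Hence

$$EF\big(\sqrt{b-e^{-2}}\,\xi,\ b\big)\le F(0,e^{-2})=D,\qquad1/2\le b\le2.$$

The function $F(\cdot,b)+2D$ is nonnegative and convex, so its value at $a$ is at most its average over $[a-1,a+1]$. For $|a|\le2$, that average is at most $C$ times its Gaussian mean above. It follows that

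$$|F(a,b)|\le CD,\qquad|a|\le2,\quad1/2\le b\le2. \tag{A.6}$$

By convexity, $r=-2F_b(1,1)\le CD$ and $|s-\kappa|=|F_a(1,1)|\le CD$. Integrating the first bound over $t$ proves the second inequality in (A.3).

Now let $t\le t_y+1$, so that $D\le g(t)\le74y^2$. The measure $Q^0$ with density $e^{g(t)-B/2}$ makes the $X_i$ independent. Under it, $A$ has mean $\kappa$, and its variance is at most the mean of $B$, which equals $-2F_b(0,1)\le4D$. Thus the event $\{|A-\kappa|\le Cy,\ R\le Cy\}$ has $Q^0$-probability at least $1/2$, and hence $P$-probability at least $e^{-74y^2}/2$. By (A.1), this event contains an outcome with $|T|\le13y$. As $A=RT$, we obtain $|\kappa|\le Cy^2$.

Together with (A.6), this proves the first bound in (A.4) and shows that $Ee^{2U}=e^{L(2\theta,2\theta^2)}\le e^{Cy^2}$. The second bound in (A.4) follows from the Cauchy–Schwarz inequality and (A.1), if $C_1$ is large. The third then follows from $U\le T^2/2$ and (A.1).

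These bounds hold up to $t_y+1$, and by (2.3) they give $K''\ge-Cy^2$ there. For $t\le t_y$ and $|u|\le1$,

$$\log(Cy)\ge K(t+u)\ge K(t)+uK'(t)-Cy^2u^2.$$

Take $u=K'(t)/(2Cy^2)$, with $C$ large enough that $|u|\le1$. This proves (A.5). ∎

Define a measure on pairs $(t,\omega)$ by

$$\Pi(dt,d\omega)=e^U\,dt\,P(d\omega)=e^{K(t)}\,dt\,Q_t(d\omega).$$

On $\{V>0\}$, the substitution $R=e^tV$ shows that

$$\Pi=e^{RT-R^2/2}\,d(\log R)\,P(d\omega). \tag{A.7}$$

By (A.2), on a set of the form $\{|T-R|\le w\}$ the variable $\log R$ has $\Pi$-density within $e^{-x}$ of $P(|\xi|\le w)$, as long as $R+w\le C_0y$ for an admissible $y$. We also use the identity

$$H(t)-B=\{s(t)-A\}+R(T-R)+\tfrac12K'(t)-\tfrac32K(t). \tag{A.8}$$

**Lemma A.2.** *Let $y$ be admissible, and put $\mathcal E_y=\{y\le R\le2y,\ |T-R|\le\sqrt y\}$. Outside a subset of $\Pi$-measure at most $Cy^{-1/2}$, every point of $\mathcal E_y$ satisfies*

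$$t\le t_y,\qquad|K(t)|\le C\log y,\qquad|K'(t)|\le y^{3/2},\qquad|H(t)-B|\le2y^{7/4}. \tag{A.9}$$

*Moreover, there is a number $\tau(y)$ that satisfies the first three inequalities in (A.9), together with $|H(\tau(y))-y^2|\le5y^{7/4}$.*

**Proof.** We discard three subsets of $\mathcal E_y$.

If $t>t_y$, then $e^{t_y}V\le2y$. By Markov's inequality, this event has probability at most $e^{2y^2-g(t_y)}=e^{-8y^2}$. On $\mathcal E_y$ we have $e^U\le e^{9y^2/2}$. By (A.7), the first subset, where $t>t_y$, has measure at most $e^{-3y^2}$.

Since $Q_t(R\ge y)\le r/y^2$, the subset where $t\le t_y$ and $K<-\log y$ has measure at most

$$y^{-3}\int_{-\infty}^{t_y}r\le C/y.$$

By Chebyshev's inequality and (A.4), the subset where $t\le t_y$ and $|A-s|>y^{7/4}$ has measure at most

$$Cy\cdot y^{-7/2}\int_{-\infty}^{t_y}r\le Cy^{-1/2}.$$

On the rest of $\mathcal E_y$, (A.9) follows from (A.4), (A.5) and (A.8).

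Finally, the part of $\mathcal E_y$ where $R\le y+y^{3/4}$ has measure at least $y^{-1/4}/2$. It therefore contains a point satisfying (A.9). Let $\tau(y)$ be the first coordinate of that point. ∎

From now on, write $\epsilon=x^{-1/16}$ and $I_0=[t_x,t_x+3]$.

**Lemma A.3.** *On $I_0$,*

$$|K|\le C\epsilon^2x^2,\qquad|K'|+|H-r|\le C\epsilon x^2,\qquad x^2/2\le r\le Cx^2,\qquad x^2/2\le H\le Cx^2.$$

**Proof.** Put $t_0=\tau(x)\le t_x$ and fix $\lambda\ge1$. We first prove the bounds on $[t_0,t_0+\lambda]$, allowing the constants in $O(\cdot)$ and the threshold for $x$ to depend on $\lambda$.

By (A.3), $t_0+\lambda\le t_{e^\lambda x}$. Lemma A.1 therefore gives $r=O(x^2)$ and $H=O(x^2)$ on this interval. For $t$ in the interval, monotonicity gives $H(t)\ge H(t_0)\ge x^2-5x^{7/4}$.

Define $y$ by $y^2=H(t)-C_\lambda x^{7/4}$, where $C_\lambda$ is so large that Lemma A.2 gives $H(\tau(y))<H(t)$. By monotonicity, $\tau(y)<t$. The point $t_1=\max\{t_0,\tau(y)\}$ then satisfies

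$$0\le t-t_1\le\lambda,\qquad|K(t_1)|+|K'(t_1)|=O(x^{3/2}),\qquad H(t)-H(t_1)=O(x^{7/4}).$$

By the Cauchy–Schwarz inequality,

$$\int_{t_1}^t\big(2H'+3\sqrt{rH'}\big)=O(x^{15/8}).$$

Inequality (2.3) bounds the derivative of $e^{-u}K'(u)$ from below. Integrating it gives $K'\ge-O(x^{15/8})$ on $[t_1,t]$, and hence $K(t)\ge-O(x^{15/8})$.

Now (A.4) and (A.5) yield $K(t)=O(\epsilon^2x^2)$ and $K'(t)=O(\epsilon x^2)$. Since $H-r=\frac32(K'-K)$, the remaining bounds follow. In particular, $r\ge x^2/2$ on $[t_0,t_0+\lambda]$.

It remains to compare $t_0$ with $t_x$. By (A.3),

$$\lambda x^2/2\le\int_{t_0}^{t_0+\lambda}r\le Cg(t_0+\lambda),$$

where $C$ does not depend on $\lambda$. So there is an absolute constant $\lambda_0$ with $g(t_0+\lambda_0)>10x^2$, that is, $t_0+\lambda_0>t_x$. Taking $\lambda=\lambda_0+3$ gives $I_0\subset[t_0,t_0+\lambda]$. ∎

The next lemma combines the two signs. Define

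$$\Delta(t)=-K(t)-\bar K(t),\qquad m(t)=\sum_iE\min(Y_i^2,1).$$

**Lemma A.4.** *For every $t$, we have $m\le Cg$ and*

$$\sum_iE\min(Y_i^4,1)\le C\Delta. \tag{A.10}$$

*Moreover, each of $|r-m|$, $m-\operatorname{Var}_tU$ and $m-\operatorname{Var}_t(A-B)$ is at most $C(\sqrt{m\Delta}+\Delta)$.*

**Proof.** The first claim follows from $g\ge\sum_iE(1-e^{-Y_i^2/2})$. For the others, put

$$\gamma_i=E(e^{-Y_i^2/2}\cosh Y_i),\qquad d_i=E(e^{-Y_i^2/2}\sinh Y_i),\qquad p_i=E\min(Y_i^2,1).$$

Then $M_i:=Ee^{Y_i-Y_i^2/2}=\gamma_i+d_i$, and $\Delta=\sum_i\Delta_i$ with

$$\Delta_i=-\log(\gamma_i^2-d_i^2)\ge1-\gamma_i+d_i^2.$$

Here we used $0<\gamma_i\le1$. Since $1-e^{-z^2/2}\cosh z\ge c\min(z^4,1)$, we get $E\min(Y_i^4,1)\le C\Delta_i$, which proves (A.10). By the Cauchy–Schwarz inequality,

$$p_i^2\le C\Delta_i,\qquad E\min(|Y_i|^3,1)\le C\sqrt{p_i\Delta_i}.$$

Let $f(z)$ be any of $z$, $z-z^2/2$ and $z-z^2$. Uniformly in $z$,

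$$f(z)^2e^{z-z^2/2}=\min(z^2,1)+O\{\min(|z|^3,1)\},$$

$$f(z)e^{z-z^2/2}=e^{-z^2/2}\sinh z+O\{\min(z^2,1)\}.$$

If $\Delta_i\le1/16$, then $|M_i-1|\le2\sqrt{\Delta_i}\le1/2$. Hence

$$E_tf(Y_i)^2=p_i+O(\sqrt{p_i\Delta_i}),\qquad\{E_tf(Y_i)\}^2=O(\Delta_i).$$

If $\Delta_i>1/16$, then $p_i\le16\Delta_i$. In this case Jensen's inequality, $z-z^2/4\le1$ and $\gamma_i-d_i\le e^{1/2}$ give

$$E_tY_i^2\le4\log E_te^{Y_i^2/4}\le4(1-\log M_i)\le4(3/2+\Delta_i)\le C\Delta_i.$$

In both cases, $|E_tY_i^2-p_i|$ and $p_i-\operatorname{Var}_tf(Y_i)$ are at most $C(\sqrt{p_i\Delta_i}+\Delta_i)$. Summing over $i$, with independence under $Q_t$ and the Cauchy–Schwarz inequality, completes the proof. ∎

Lemma A.3, applied to both signs, gives $\Delta\le C\epsilon^2x^2$ on $I_0$. Put $h=\frac12\log H$. Lemmas A.3 and A.4 and Proposition 2.1 now show that, on $I_0$,

$$m\ge x^2/3,\qquad h'=\frac{H'}{2H}\ge1-C\epsilon,\qquad K''\ge-C\epsilon x^2. \tag{A.11}$$

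We use these bounds to improve the lower bound on $K$ from $-C\epsilon^2x^2$ to nearly zero, for most $t$.

**Lemma A.5.** *Let $I=[t_x+1,t_x+2]$ and $W=x^{1/96}$. Then $\int_I(1-e^K)_+\le C/W$.*

**Proof.** *Step 1: two integral bounds.* For $t\in I_0$, we have $s\ge x^2/3$ and $\operatorname{Var}_tA\le r\le Cx^2$. So the event $\{A\ge x^2/4,\ B\le4r\}$ has $Q_t$-probability at least $1/2$. On this event, $|T|\le Cx$ implies $R=A/T\ge cx$. By (A.4), applied with $y=e^3x$,

$$e^{K(t)}/2\le1+E(e^U;\ cx\le R\le Cx,\ |T|\le Cx).$$

Integrating over $t$ and using (A.7) and (A.2), we obtain

$$\int_{I_0}e^K\le C. \tag{A.12}$$

Let $I_1=[t_x+1/2,t_x+5/2]$. Take a smooth function $\chi$ supported in $I_0$, with $0\le\chi\le1$, $\chi=1$ on $I_1$ and $|\chi'|\le C$. Integration by parts, (A.11), (A.12) and Lemma A.3 give

$$\int_{I_1}e^K(K')^2\le\int\chi e^K(K')^2=-\int e^K(\chi K''+\chi'K')\le C\epsilon x^2. \tag{A.13}$$

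*Step 2: $\log R$ is close to $h(t)$.* Let

$$\mathcal E=\{\log R\in h(I),\ |T-R|\le W\}.$$

On $\mathcal E$, the variable $\log R$ has $\Pi$-density at least $1-2W^{-2}$ over $h(I)$. By Lemma A.3, $\mathcal E$ is covered by a bounded number of sets $\mathcal E_y$ with $x/2\le y\le Cx$. By Lemma A.2, outside a subset of measure $Cx^{-1/2}$,

$$|K(t)|\le C\log x,\qquad|H(t)-B|\le Cx^{7/4}.$$

The second bound forces $t\in I_1$. Indeed, $B\in H(I)$, the function $H$ is nondecreasing on $\mathbb R$, and by (A.11) it increases by at least $cx^2$ on each component of $I_1\setminus I$.

Among points with $t\in I_1$, the set $\{|A-s|>Wx\}$ has measure at most $CW^{-2}$, by Chebyshev's inequality and (A.12). The set $\{|K'|>x\}$ has measure at most $C\epsilon\le CW^{-2}$, by (A.13). At the remaining points, (A.8) gives $|H(t)-B|\le CWx$. Thus there are a set $\mathcal B$ with $\Pi(\mathcal B)\le CW^{-2}$ and an absolute constant $C_2$ such that

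$$t\in I_1\quad\text{and}\quad|h(t)-\log R|\le C_2W/x\qquad\text{on }\mathcal E\setminus\mathcal B. \tag{A.14}$$

*Step 3: local averages of $e^K$.* Partition $I$ into intervals $J$ of equal length $\ell\in[W^2/x,\,2W^2/x]$. Consider a point of $\mathcal E\setminus\mathcal B$ at which $\log R$ lies in $h(J)$, at distance more than $C_2W/x$ from its endpoints. By (A.14), this point has $t\in J$. The length of $h(J)$ is at least $(1-C\epsilon)\ell$, so

$$\int_Je^K\ge(1-2W^{-2})\{(1-C\epsilon)\ell-2C_2W/x\}-\Pi\big(\mathcal B\cap\{\log R\in h(J)\}\big).$$

Summing over the $1/\ell$ intervals gives

$$\sum_J\Big(\ell-\int_Je^K\Big)_+\le C/W.$$

On $J$, the function $e^K$ differs from its average by at most $\int_J|K'|e^K$. By (A.12), (A.13) and the Cauchy–Schwarz inequality,

$$\int_I(1-e^K)_+\le\frac CW+\ell\int_I|K'|e^K\le\frac CW+CW^2\sqrt\epsilon.$$

Since $W^2\sqrt\epsilon=1/W$, the lemma follows. ∎

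**Proof of Theorem 2.1.** Apply Lemma A.5 to both signs, noting that the interval $I$ is the same for both. There is then a single $t\in I$ at which

$$(1-e^K)_++(1-e^{\bar K})_+\le C/W.$$

Hence $\Delta(t)\le C/W$, and (A.10) gives $\sum_iE\min(Y_i^4,1)\le C/W$.

This sum bounds both $P(\max_i|Y_i|>1)$ and the variance of $\sum_i\min(Y_i^2,1)$. So, with probability at least $1-C/W$,

$$\max_i|Y_i|\le1\qquad\text{and}\qquad|B-m|\le1.$$

Put $v=\sqrt m/\theta$. On this event, $\max_i|X_i|\le v/\sqrt m$ and $|V/v-1|\le1/m$. Since $m\ge x^2/3$ and $W=\{\log(1/\delta)\}^{1/288}$, (2.1) follows. ∎

**Proof of Theorem 2.2.** Under (i), Pólya's theorem gives $\delta\to0$. Theorem 2.1 and Slutsky's theorem then give (ii). Conversely, (ii) implies (i) by Slutsky's theorem.

It remains to compare (ii) and (iii). By independence, the first condition in (iii) is equivalent to $\max_i|X_{ni}|/v_n\to0$ in probability. Assume that it holds. Then, with probability tending to one, $S_n/v_n=\sum_iZ_{ni}$ and $V_n^2/v_n^2=\sum_iZ_{ni}^2$. For every $\varepsilon>0$,

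$$\operatorname{Var}\Big(\sum_iZ_{ni}^2\Big)\le\sum_iEZ_{ni}^4\le\varepsilon^2\sum_iEZ_{ni}^2+o(1).$$

Thus $V_n/v_n\to1$ in probability if and only if $\sum_iEZ_{ni}^2\to1$.

In that case $\sum_iEZ_{ni}^4\to0$. By Lyapunov's theorem, $\sum_i(Z_{ni}-EZ_{ni})$ converges to a centered, possibly degenerate, normal law along every subsequence on which its variance converges. Therefore $S_n/v_n\Rightarrow N(0,1)$ if and only if $\sum_iEZ_{ni}\to0$ and $\sum_i\operatorname{Var}Z_{ni}\to1$. These are equivalent to the last two conditions in (iii). ∎

**Proof of Theorem 2.3.** Take $\mu=0$, and put $T_n=S_n/V_n$. With probability tending to one, the denominator of $\hat T_n$ is nonzero, and then

$$T_n=\hat T_n(1+\hat T_n^2/k_n)^{-1/2}.$$

Hence $T_n\Rightarrow N(0,1)$, and Theorem 2.2 gives (1.3). The weights

$$w_{ni}=\frac{X_{ni}-\bar X}{\{\sum_j(X_{nj}-\bar X)^2\}^{1/2}}$$

satisfy $\sum_iw_{ni}^2=1$ and

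$$\max_i|w_{ni}|\le\frac{2\max_i|X_{ni}|}{V_n(1-T_n^2/k_n)^{1/2}}\to0\quad\text{in probability}.$$

For deterministic weights with these two properties, Lindeberg's theorem gives $\sum_iw_{ni}\alpha_i\Rightarrow N(0,1)$. The weak law for weighted sums gives $\sum_iw_{ni}^2\alpha_i^2\to1$ in probability. Now

$$\hat T_n^*=\frac{\sum_iw_{ni}\alpha_i}{\{\sum_iw_{ni}^2\alpha_i^2-(\sum_iw_{ni}\alpha_i)^2/k_n\}^{1/2}}.$$

Passing to subsequences along which $\max_i|w_{ni}|\to0$ almost surely, we conclude that $\sup_u|P^*(\hat T_n^*\le u)-\Phi(u)|\to0$ in probability. Pólya's theorem, applied to $\hat T_n$, finishes the proof. ∎

**Proof of Theorem 2.4.** By induction on the number of blocks, the law of $(G_1,\ldots,G_{\ell_n})$ is within total variation distance $\ell_n\beta(q_n)$ of the product of its marginals; see Yu [20]. This distance tends to zero. Every condition and conclusion in Theorems 2.2 and 2.3 is therefore unchanged when the $G_j$ are replaced by independent copies. This proves (i), and we may assume independence in (ii).

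The variances $EG_j^2$ are comparable to $\Sigma^2(j)$. If (2.4) holds, uniform integrability gives Lindeberg's condition. Hence Theorem 2.2(iii) holds with $v_n^2=\sum_jEG_j^2$.

Conversely, suppose that $T_n^{\rm bl}\Rightarrow N(0,1)$, and let $v_n$ be as in Theorem 2.2(ii). Uniform integrability and the lower bound on the means give a number $a>0$ such that $P\{|G_j|>a\Sigma(j)\}\ge a$ for all $j$ and $n$. Since $\max_j|G_j|/v_n\to0$ in probability, it follows that $\max_j\Sigma(j)/v_n\to0$.

Also $\sum_jG_j^2=O_p\{\sum_j\Sigma^2(j)\}$ and $\sum_jG_j^2/v_n^2\to1$ in probability. Thus $v_n^2=O\{\sum_j\Sigma^2(j)\}$, and (2.4) follows. ∎
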